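\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\title{Quantum Modularity of the Invariants of $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Witten--Reshetikhin--Turaev invariant of every closed
oriented $3$-manifold is an entry of a vector that transforms under
$SL_2(\Z)$ by matrices meromorphic on a cut plane. The same holds for
Turaev--Viro and Kashaev invariants. For every hyperbolic manifold with
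cusps or geodesic boundary, we deduce that the Turaev--Viro invariants
grow at least at the rate given by the volume on approach to a dense set
of roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

The Witten--Reshetikhin--Turaev invariant of a closed $3$-manifold
\cite{RT,Wi} assigns a number to each root of unity. Its definition gives
no analytic relation between the numbers assigned to different roots.
Bullock, Frohman and Kania-Bartoszy\'nska \cite{BFK} proposed that for all
manifolds these numbers come from holomorphic functions on the unit disk.
They were guided by the work of Lawrence and Zagier \cite{LZ}, and as a
first step they extended the Yang--Mills measure on the skein algebra of a
surface off the unit circle. Here we give an analytic continuation that is
valid for every $3$-manifold.

The invariant of a hyperbolic manifold is expected to be unbounded near
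every root of unity. Zagier \cite{Z}, and then Garoufalidis and Zagier
\cite{GZ}, found that the object to continue is the law by which the
invariant transforms under the modular group. Write the root of unity as
$e^{2\pi ix}$ with $x\in\Q$. Their {\em quantum modularity} predicts a
vector $\J(x)$, with the invariant as one entry, such that
\begin{equation}\label{law}
\J(\gamma x)=W_\gamma(x)\,\J(x),\qquad \gamma\in SL_2(\Z),
\end{equation}
where the matrix $W_\gamma$ extends analytically to the complex plane cut
along a ray.

Modularity has so far been established for particular manifolds. These
include Seifert homology spheres \cite{LZ,Hi}, the simplest hyperbolic
knots \cite{GZ,GGMW,BD}, and a closed hyperbolic manifold studied by
Wheeler \cite{Wh}. Garoufalidis and Wheeler \cite{GW} formulate it as a
property of $q$-difference equations and verify it in examples. Recent
related work on $q$-series and analytic extensions is in \cite{Pa,KMM}.

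Theorem \ref{main} proves (\ref{law}), with $W_\gamma$ meromorphic on the
cut plane, for the invariant of any link in any closed oriented
$3$-manifold. It also covers the Turaev--Viro invariant $TV_M$ of any
compact manifold with boundary, and the Kashaev invariant of any link. One
consequence is that the invariants of a manifold at consecutive levels
$r,r+1,\dots$ satisfy a linear recurrence whose coefficients are
convergent power series in $1/r$.

The matrices $W_\gamma$ carry geometric information. Chen and Yang
\cite{CY} conjectured that $\frac{2\pi}{r}\log|TV_M(2/r)|$ tends to the
volume of $M$ as $r$ runs through the odd integers. This is known for
special families of manifolds \cite{DKY,BDKY,MWY,Sh}. Zagier's form of the
volume conjecture \cite{Z} predicts the same growth on approach to any root
of unity. Theorem \ref{volume} proves the lower bound, with the exact
constant, at a dense set of roots of unity. Let $M$ be any hyperbolic
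manifold with cusps or with totally geodesic boundary. We find
$\gamma_1,\dots,\gamma_s\in SL_2(\Z)$, with the points $\gamma_i(\infty)$ in
any prescribed interval, such that
\[
\max_i|TV_M(\gamma_iX)|\ \geq\ X^{-C}e^{\vol(M)X/\pi}\,|TV_M(X)|
\]
for all large rational $X$.

These results fall short of the full conjectures in the following ways.
We allow $W_\gamma$ to have poles, and we do not match the entries of $\J$
with flat connections as in \cite{GZ}. We prove no upper bound on growth.
We also cannot prescribe the $\gamma_i$, so we do not obtain the lower bound
along the particular sequence $2/r$ of Chen and Yang.

Both theorems come from one identity. We pair a state sum at $x$ with the
integral of the reciprocal of its summand, using a Cauchy kernel. The
residues give the state sum at $-1/x$, and a determinant removes the
kernel. The residue calculation follows Garoufalidis and Kashaev \cite{GK}.
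The pairing is modeled on the twisted period relations of Cho and Matsumoto
\cite{CM}, and the determinant is the classical Bezoutian. The use of angle
structures to control such integrals comes from Andersen and Kashaev
\cite{AK}. The integrals that arise for $TV_M$ are relatives of those of
Liu, Ming, Sun, Wu and Yang \cite{LMSWY}.

Section 2 fixes notation and writes the invariants as sums over a box.
Section 3 proves the basic identity for such sums. Section 4 derives
quantum modularity, and Section 5 derives the bound by the volume.

\section{Preliminaries}

Put $e(x)=e^{2\pi ix}$. A rational number is always written $x=a/c$ in
lowest terms with $c>0$, so that $a$ and $c$ are functions of $x$. A
{\em congruence function} $\chi(x)$ is one that depends only on $a$ and $c$
modulo a fixed integer. A set is {\em discrete} if it has no accumulation
point in the domain under discussion. The variable of the Kauffman bracket
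is $t=e(x/4)$. Set
\[ \{k\}=2\sin\pi kx,\qquad [k]=\{k\}/\{1\},\qquad
\{k\}!=\{1\}\{2\}\cdots\{k\}. \]
The factorial is nonzero for $0\leq k<c$. The number $\{c-1\}!$ has
absolute value $c$ and sign $(-1)^{(a-1)(c-1)/2}$, and
$\{c-k\}=(-1)^{a+1}\{k\}$. Hence
\begin{equation}\label{reflect}
\{k\}!\,\{k'\}!=(-1)^{(a+1)k'+(a-1)(c-1)/2}\,c\qquad\text{if }k+k'=c-1.
\end{equation}

A {\em state sum} is a function of $x$ of the form
\begin{equation}\label{state}
\sum_k \frac{e(xP(k)+\mu\cdot k)}{\prod_{i\in F}\{k_i\}!}.
\end{equation}
Here $F\subset\{1,\dots,d\}$, $\mu\in\Q^d$, and $P$ is a rational polynomial
of degree at most two. The sum is over the integer points of $[0,c)^d$
that satisfy finitely many equations $E_\nu(k)=b_\nu c$, where $b_\nu\in\Z$
and $E_\nu$ is affine linear with integer coefficients. If there are no
equations we call it a {\em box sum}.

Let $\HH$ be the space spanned by state sums multiplied by congruence
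functions, integer powers of $c$, and rational functions of $e(x/m)$ for
$m\geq1$. Its elements are defined off a discrete subset of $\R$. They are
periodic, and $\HH$ is closed under products.

We consider three invariants. Let $M$ be closed and oriented, presented by
surgery, and let $L$ be a framed link in $M$. Color the surgery curves by
$\omega=\sum_{n=0}^{c-2}(-1)^n[n+1]s_n$, where $s_n$ is the core of the
annulus carrying the $n$th Jones--Wenzl idempotent. The
Witten--Reshetikhin--Turaev invariant is
\[ Z_{M,L}(x)=\langle\omega,\dots,\omega,L\rangle\,
\omega_+^{-n_+}\omega_-^{-n_-}. \]
Here $\omega_\pm$ is the bracket of the $\pm1$-framed unknot colored by
$\omega$, and $n_\pm$ count the positive and negative eigenvalues of the
linking matrix \cite{BHMV,KL}. This is defined when $4\nmid a$, and we set
$Z_{M,L}=0$ otherwise. The usual level $r$ invariant is $Z_{M,L}(1/r)$.

The Kashaev invariant of a link in $S^3$ is its normalized Jones polynomial
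at $e(x)$, colored by the $c$-dimensional representation \cite{MM}.

Finally let $M$ be compact with nonempty boundary, and choose an ideal
triangulation. Substituting the formulas of \cite{KL} for theta and
tetrahedral networks in the Turaev--Viro sum \cite{TV,CY} gives
$TV_M=\{1\}^{g}f_M$, where $-g$ is the Euler characteristic of $M$ and
\begin{multline}\label{tv}
f_M=\sum\ \prod_{\text{edges}}(-1)^{n_e}\{n_e+1\}
\prod_{\text{faces}}(-1)^\alpha
\frac{\{\alpha-n\}!\{\alpha-n'\}!\{\alpha-n''\}!}{\{\alpha+1\}!}\\
\times\prod_{\text{tetrahedra}}
\frac{(-1)^z\{z+1\}!}{\prod_{i=1}^4\{z-\alpha_i\}!\prod_{j=1}^3\{\beta_j-z\}!}.
\end{multline}
There is an integer $n_e$ for each edge and an integer $z$ for each
tetrahedron. A face with colors $n,n',n''$ has $\alpha=(n+n'+n'')/2$. In a
tetrahedron the $\alpha_i$ belong to the four faces, and $\beta_j$ is half
the sum of the colors outside the $j$th pair of opposite edges. The sum is
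over all choices for which every factorial has an integer argument in
$[0,c)$. Note that $TV_M(-x)=TV_M(x)$, and that $TV_M(x)=1$ when $c=2$.

\begin{lemma}\label{inH}
These three invariants belong to $\HH$.
\end{lemma}

\proof Consider (\ref{tv}). Expand each $\{n_e+1\}$ into two exponentials,
and use (\ref{reflect}) to move every factorial to the denominator. Take as
variables the numbers $n_e+1$ and the arguments of the factorials, and
impose the linear equations that hold among them. This writes $f_M$ as a
combination of state sums with coefficients $\chi c^s$.

The same steps apply to the $R$-matrix formula for colored Jones
polynomials \cite{KM}. That formula sums over integer labels subject to
linear equations and inequalities. Each term is a product of a character,
a quadratic power of $t$, and a ratio of factorials of linear forms smaller
than the dimensions of the colors. Inequalities become equations on adding
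slack variables. A color of dimension $c$ is described by a variable set
equal to $c-1$. So the Kashaev invariant and the brackets
$\langle\omega,\dots,\omega,L\rangle$ and $\omega_\pm$ lie in $\HH$.
Finally, $\omega_+\omega_-$ is $c/(2\sin^2\pi x)$ for odd $a$ and
$c/\sin^2\pi x$ for $a\equiv2\pmod4$. This expresses $\omega_\pm^{-1}$
through $\omega_\mp$. \qed

\begin{lemma}\label{box}
Every state sum is a linear combination of box sums with coefficients
$\chi c^s$.
\end{lemma}

\proof Choose an integer $m_0$ with $|E_\nu(k)-b_\nu c|<m_0c$ on $[0,c)^d$.
For any integer $l_0$, and any integer $n$ with $|n|<m_0c$,
\begin{equation}\label{delta}
\frac1{m_0c}\sum_{s=0}^{m_0-1}\ \sum_{l=l_0}^{l_0+c-1}
e\Big(\frac{(lx+s)n}{m_0}\Big)=\delta_{n,0},
\end{equation}
because $la+sc$ runs once through the residues modulo $m_0c$. Use this to
impose each equation. The new variables are the $l-l_0$, and $P$ becomes
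$P(k)+\sum_\nu l_\nu E_\nu(k)/m_0$. The remaining factors are characters of
$(k,l)$ and constants that depend only on $s$ and on $a,c$ modulo $m_0$.
\qed

We need the double sine function $S(v)$ with periods $1$ and $1/\tau$, for
$\tau$ in $\C'=\C\setminus(-\infty,0]$. The following properties are
standard; see \cite{Ru} or \cite[Appendix A]{AK}. The function is
meromorphic in $(v,\tau)$, with poles only at $v=-n-n'/\tau$ for integers
$n,n'\geq0$. It satisfies $S(1)=\sqrt\tau$ and
\begin{equation}\label{shift}
S(v+1)=2\sin(\pi\tau v)S(v),\qquad S(v+1/\tau)=2\sin(\pi v)S(v).
\end{equation}
On a line $v=v_0+iy/\sqrt\tau$, locally uniformly in $v_0$ and $\tau$,
\begin{equation}\label{asym}
S(v)\sim C_\pm(\tau)\,e\big(\mp\tfrac14\,v(\tau v-\tau-1)\big)
\qquad\text{as }y\to\pm\infty,
\end{equation}
with $C_\pm(\tau)\neq0$. In particular $S$ grows at most exponentially
there. For $\tau>0$ and $w=\tau(v-\frac12)$ with $0\leq\re w\leq1$,
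\begin{equation}\label{integral}
\log S(v)=\int_0^\infty\left(\frac{\sinh((1-2w)s)}{\sinh(\tau s)\sinh s}
-\frac{1-2w}{\tau s}\right)\frac{ds}{2s}.
\end{equation}

\section{Sums over a Box}

In this section we fix $d$, $F$ and a rational quadratic form
$Q(k)=\frac12k\cdot Bk$ with $B$ symmetric. Let $m$ be a multiple of $4$
such that $mB$ has even integer entries, and put $p=e(x/m)$.

For $I\subset\{1,\dots,d\}$ and $\lambda,\mu\in\frac1m\Z^d$, let
$\Sigma^I_{\lambda,\mu}$ be the sum (\ref{state}) with $P=Q+\lambda\cdot k$,
taken over $0\leq k_i<c$ for $i\in I$ and $k_i=0$ for $i\notin I$. Let
$\BB$ be the span over $\C(p)$ of the functions
\[ \chi\,c^{-s}\,\Sigma^I_{\lambda,\mu},\qquad 0\leq s\leq d-|I|, \]
where $\chi$ is a congruence function modulo $m$. Functions that agree off
a discrete set are identified.

We will meet {\em boundary sums}, in which a variable $k_i$ is fixed at $0$
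or at $c$. In the second case its factorial, if it has one, is
$\{c-1\}!=\pm c$. Since $xc=a$, setting $k_i=c$ in the numerator produces a
congruence function and a character of the other variables that depends on
$a$ modulo $m$. So a boundary sum is a combination of sums with $i$ removed
from $I$, with at most one extra factor $c^{-1}$.

\begin{lemma}\label{finite}
The space $\BB$ is finite dimensional over $\C(p)$, and it is preserved by
the substitutions $x\mapsto x\pm1$.
\end{lemma}

\proof These substitutions multiply $p$ by a constant, and multiply each
summand by a function of $k$ modulo $m$. Such a function is a combination
of characters. This proves the second assertion.

The first is a case of Sabbah's theorem \cite{Sa}, and we include the
counting argument. There are finitely many $\mu$ modulo $\Z^d$. By induction
on $|I|$ it is enough to fix $\mu$ and show that the
$\Sigma^I_{\lambda,\mu}$ span a finite dimensional space modulo boundary
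sums. We may take $I=\{1,\dots,d\}$.

Let $\mathcal L$ be the space of Laurent polynomials over $\C(p)$ in
$z_i=p^{k_i}$, and let $\sigma_i$ be the shift $k_i\mapsto k_i+1$. Put
$G=e(xQ(k)+\mu\cdot k)$ and $\tilde\sigma_i=G^{-1}\sigma_iG$, which is a
monomial times $\sigma_i$. Let $r_i=\tilde\sigma_i-\{k_i\}$ for $i\in F$ and
$r_i=\tilde\sigma_i-1$ otherwise. For $\ell\in\mathcal L$, the sum of
$G\cdot r_i\ell/\prod_F\{k_j\}!$ over the box telescopes to boundary sums.
So we must show that $\mathcal L/\sum r_i\mathcal L$ is finite dimensional.

Let $\mathbb T$ be the algebra generated by the $z_i^{\pm1}$ and
$\sigma_i^{\pm1}$. The space in question is $\NN/\sum\NN(\sigma_i-1)$, for
the right module $\NN=\mathbb T/\sum r_i\mathbb T$. In the generators
$z_i,\tilde\sigma_i$ the algebra $\mathbb T$ is a tensor product of $d$
domains of quadratic growth, and $\NN$ is a tensor product of their
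quotients by nonzero principal right ideals. Hence $\NN$ has an exhaustive
filtration with $\dim\NN_n=O(n^d)$, such that each $z_i^{\pm1}$ and
$\sigma_i^{\pm1}$ maps $\NN_n$ to $\NN_{n+1}$.

We claim that $\NN/\NN(\sigma_d-1)$ has the same property for the first
$d-1$ pairs of generators, with growth $O(n^{d-1})$. Let $K_n$ be the kernel
of $\sigma_d-1$ on $\NN_n$. The subspaces $K_nz_d^j\subset\NN_{2n}$,
$|j|\leq n$, belong to distinct eigenvalues of $\sigma_d$. So
$\dim K_n=O(n^{d-1})$. The image of $\NN_n$ in the quotient has dimension at
most
\[ \dim\NN_n-\dim\NN_{n-1}+\dim K_{n-1}. \]
The dimension of the image is nondecreasing in $n$, so averaging this bound
over $(n,2n]$ proves the claim. After $d$ steps we have an exhaustive
filtration by spaces of bounded dimension. \qed

The next proposition is the basic identity.

\begin{prop}\label{identity}
Let $\Omega$ be open and relatively compact in $\C'$. There is a finite sum
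\[ \Sigma^I_{\lambda,\mu}(-1/x)=\sum_n w_n(x)\,g_n(x), \]
valid for every rational $x\in\Omega$, in which each $w_n$ is holomorphic on
$\Omega$ and each $g_n$ has the form $\chi c^{-s}\Sigma^{I'}_{\lambda',\mu'}$
with $I'\subset I$ and $0\leq s\leq|I|-|I'|$.
\end{prop}

\proof Again take $I=\{1,\dots,d\}$. Let $x=a/c>0$, and let $S$ be the
double sine function with $\tau=x$. The denominator of $-1/x$ is $a$. Write
$\{j\}!'$ for the factorial at $1/x$, so that the factorial at $-1/x$ is
$(-1)^j\{j\}!'$. Characters are constant on residue classes modulo $m$, so
it is enough to treat
\[ \Sigma_h=\sum_{\substack{j\in[0,a)^d\\ j\equiv h\ (m)}}
\frac{e\big(-(Q(j)+\lambda\cdot j)/x\big)}{\prod_{i\in F}\{j_i\}!'},
\qquad h\in\Z^d. \]
For $k\in\Z^d$ and $v\in\C^d$ put
\begin{gather*}
u_i=e\Big(\frac{x(k_i-v_i)-h_i}{m}\Big),\\
\Psi(k,v)=e\big(xQ(k)-xQ(v)-k\cdot Bh+\lambda\cdot(v-k)\big).
\end{gather*}
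Choose real base points $o_i$ with $0<xo_i<1$.

\smallskip
{\em One variable.} Fix $i$ and drop it from the notation. For $0\leq k<c$
let
\[ \Theta(k,v)=(-1)^{hk}\frac{S(v+1)}{\{k\}!}\quad\text{if }i\in F,
\qquad \Theta(k,v)=1\quad\text{if }i\notin F, \]
and let $\Theta=0$ for all other $k$. Define $(DG)(k,v)=G(k-1,v-1)$, so that
$Du=u$. For an integer $N$ put
\[ \int_o^*G=\int_{o-i\infty}^{o}u^NG\,dv+\int_o^{o+i\infty}u^{-N}G\,dv. \]
Let $G$ be entire in $v$, with at most exponential growth in vertical
strips. When $N$ is large compared with the growth of $\Theta G$, the
following integrals converge absolutely:
\begin{align*}
\mathsf C(G)&=\sum_k\int_o^*\frac{\Theta G}{1-u},\qquad
\mathsf A(G)=\sum_k\int_o^*\Theta G,\\
\mathsf P(G)&=\sum_k\int_o^*\frac{\Theta-D\Theta}{1-u}\,DG
-\sum_k\int_{o-1}^{o}\frac{u^N-u^{-N}}{1-u}\,\Theta G\,dv.
\end{align*}
For now we exclude the finitely many $o$ for which a pole lies on a
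contour. Let $\mathsf R(G)$ be $m/x$ times the sum of $\Theta G$ over the
pairs $(k,v)$ with $u=1$ and $o-1<v<o$. We claim that
\begin{equation}\label{one}
\mathsf A(G)=\mathsf C\big((1-u)G\big),\qquad
\mathsf P(G)=\mathsf R(G)+\mathsf C\big((D-1)G\big).
\end{equation}
The first equation is clear. For the second, a change of variables gives
\[ \mathsf C(DG)=\sum_k\int_{o-1}^*\frac{\Theta G}{1-u}
+\sum_k\int_o^*\frac{\Theta-D\Theta}{1-u}\,DG. \]
The function $\Theta$ has no poles in the strip $o-1\leq\re v\leq o$, and
$1/(1-u)$ has residue $m/(2\pi ix)$ at each of its poles. Cauchy's theorem
in the upper and lower halves of the strip gives
\[ \mathsf C(G)-\sum_k\int_{o-1}^*\frac{\Theta G}{1-u}
=\mathsf R(G)+\sum_k\int_{o-1}^{o}\frac{u^N-u^{-N}}{1-u}\,\Theta G\,dv. \]
These two formulas prove (\ref{one}).

\smallskip
{\em The residues.} The equation $u=1$ says that $v=k-j/x$ with
$j\equiv h\pmod m$. Since $0<xo<1$, the solutions with $0\leq k<c$ and
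$o-1<v<o$ correspond bijectively to those $j$ with $0\leq j<a$. By
(\ref{shift}),
\[ S(k+1-j/x)=(-1)^{jk}\sqrt x\;\{k\}!/\{j\}!'. \]
So $\Theta=\sqrt x/\{j\}!'$ at such a point when $i\in F$. In $d$ variables,
at $v=k-j/x$ we have $xQ(k)-xQ(v)=k\cdot Bj-Q(j)/x$, and $k\cdot B(j-h)$ is
an integer. Therefore
\begin{equation}\label{res}
(\mathsf R_1\cdots\mathsf R_d)(\Psi)=(m/x)^d\,x^{|F|/2}\,\Sigma_h,
\end{equation}
where a subscript indicates the pair of variables on which an operation
acts.

\smallskip
{\em The determinant.} We have $D_i\Psi=\hat u_i\Psi$, where
$\hat u_i=\prod_ju_j^{-mB_{ij}}$. Choose Laurent polynomials $n_{ij}(u)$
with integer coefficients such that
\[ 1-\hat u_i=\sum_jn_{ij}(u)\,(1-u_j). \]
For $K\subset\{1,\dots,d\}$ let $n_K$ be the principal submatrix on $K$, and
let $\mathsf A_K=\prod_{i\in K}\mathsf A_i$, and similarly for the other
operations. We claim that
\begin{equation}\label{bez}
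\sum_K(\mathsf A_K\mathsf P_{K^c})(\Psi\det n_K)
=(\mathsf R_1\cdots\mathsf R_d)(\Psi).
\end{equation}
On $\Psi$ times a Laurent polynomial in $u$, the operator $D_i$ acts as
multiplication by $\hat u_i$. Substitute (\ref{one}) in the left side, and
collect the terms in which $\mathsf C$ acts on a given set $K$ of variables.
By the expansion of a determinant in principal minors, the result is
\[ \sum_K(\mathsf C_K\mathsf R_{K^c})\Big(\Psi\,
\det\big[(1-u_i)n_{ij}-\delta_{ij}(1-\hat u_i)\big]_{i,j\in K}\Big). \]
The operation $\mathsf R_{K^c}$ sets $u_j=1$ for $j\notin K$. After this
substitution the matrix annihilates the vector $(1-u_j)_{j\in K}$. So its
determinant vanishes unless $K$ is empty, which proves (\ref{bez}).

\smallskip
{\em Separation of variables.} The left side of (\ref{bez}) involves only
$\mathsf A$ and $\mathsf P$. If $i\in F$ and $0\leq k<c$, then
\[ \Theta-D\Theta=(-1)^{hk}\frac{S(v)}{\{k\}!}
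\big(2\sin\pi xv-(-1)^h\,2\sin\pi xk\big). \]
The last factor is a Laurent polynomial in $e(xk/m)$ and $e(xv/m)$ that
vanishes when $u=1$, so it is divisible by $1-u$. At $k=c$ we have
$\Theta-D\Theta=\pm S(v)/\{c-1\}!$. If $i\notin F$, then
$\Theta-D\Theta=\delta_{k,0}-\delta_{k,c}$. At $k=0$ and at $k=c$ we have
$u=\zeta e(-xv/m)$, where $\zeta^m=1$ and $\zeta$ depends only on $a$ modulo
$m$.

So every integrand is a finite sum of products of a function of $k$ and a
function of $v$. Separate the residue classes of $(a,c)$ by congruence
functions. The sums over $k$ are then functions $g_n$ of the stated form.
Apart from constants and the power of $x$ in (\ref{res}), their
coefficients are the values at $\tau=x$ of integrals
\begin{equation}\label{w}
w(\tau)=\int e\big(-\tau Q(v)+\lambda\cdot v\big)\prod_i\phi_i(v_i)\,dv.
\end{equation}
Each $v_i$ runs over the segment $[o_i-1,o_i]$ or over one of the two rays
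from $o_i$. On a segment, $\phi_i(v)=e(n\tau v/m)S(v+1)$ for an integer $n$.
On the upper or lower ray, $\phi_i(v)$ is $e((n\pm N)\tau v/m)$ times $S(v)$
or $S(v+1)$, possibly divided by $1-\zeta e(-\tau v/m)$, and there $|n|$ is
bounded independently of $N$. The factor $S$ is omitted when $i\notin F$.
These integrals are continuous in $o_i$ for $0<xo_i<1$, so (\ref{bez}) holds
for all such base points.

\smallskip
{\em Continuation.} For $\tau\in\C'$ take $o_i=1/(2\tau)$ and the rays
$o_i\pm iy/\sqrt\tau$, $y\geq0$. On these rays $\re(\sqrt\tau\,v)$ equals
$\frac12\re\tau^{-1/2}>0$. The same quantity is nonpositive at the poles of
$S$, and is an integer multiple of $\re\tau^{-1/2}$ at the zeros of
$1-\zeta e(-\tau v/m)$. So the rays meet no poles, and neither do the
segments. The part of $\tau Q(v)$ that is quadratic in the ray parameters is
real. By (\ref{asym}), all factors other than $e(\pm N\tau v_i/m)$ grow at
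most exponentially, uniformly for $\tau\in\Omega$. The factor
$e(\pm N\tau v_i/m)$ decays like $\exp(-2\pi Ny\re\sqrt\tau/m)$. For large
$N$ the integrals (\ref{w}) therefore converge uniformly on $\Omega$ and are
holomorphic there. \qed

\section{Quantum Modularity}

For $\gamma\in SL_2(\Z)$ with lower row $(\gamma_{21},\gamma_{22})$, let
\[ \C_\gamma=\{\tau\in\C:\ \gamma_{21}\tau+\gamma_{22}\in\C'\}. \]
Each real $\xi$ with $\gamma\xi\neq\infty$ lies in $\C_\gamma$ or in
$\C_{-\gamma}$. The {\em germ} at $\xi\in\R$ of a function on $\Q$ is its
restriction to an arbitrarily small punctured neighborhood of $\xi$. These
germs form a vector space over the field $\mathcal M_\xi$ of germs of
meromorphic functions at $\xi$.

\begin{theorem}\label{main}
Let $f$ be a nonzero element of $\HH$. There is a column vector
$\J=(J_1,\dots,J_\rho)$ of elements of $\HH$, with $J_1=f$, that has the
following properties.
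\begin{enumerate}
\item For each $\gamma\in SL_2(\Z)$ there is an invertible matrix $W_\gamma$
of meromorphic functions on $\C_\gamma$ such that
\[ \J(\gamma x)=W_\gamma(x)\,\J(x) \]
for all rational $x\in\C_\gamma$ outside a discrete set.
\item At every $\xi\in\R$ the germs of $J_1,\dots,J_\rho$ are linearly
independent over $\mathcal M_\xi$.
\end{enumerate}
We can also arrange that finitely many given elements of $\HH$ are, off a
discrete set, combinations of the $J_i$ with coefficients meromorphic on
$\C$.
\end{theorem}

By the second property the matrices are unique. They therefore satisfy
$W_{\gamma\gamma'}(x)=W_\gamma(\gamma'x)W_{\gamma'}(x)$ for real $x$ at which
the right side is defined.

\proof By Lemma \ref{box}, all the given functions lie in a finite sum of
spaces $c^s\BB$ with a common $m$. By Lemma \ref{finite} this sum is spanned
by the entries of a finite column vector $\G$, and we include the given
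functions among the entries. We first show that every $\gamma$ has the
following property.
\begin{itemize}
\item[$(*)$] On each relatively compact open $\Omega\subset\C_\gamma$ there
is a meromorphic matrix $A$ with $\G(\gamma x)=A(x)\G(x)$ for all but
finitely many rational $x\in\Omega$.
\end{itemize}
For translations this is Lemma \ref{finite}. For $x\mapsto-1/x$ on $\C'$ it
follows from Proposition \ref{identity}, since this map replaces $c$ by $xc$
and takes congruence functions to congruence functions.

Suppose $\gamma_{21}>0$. Let $n=\lceil\gamma_{22}/\gamma_{21}\rceil$ and
write $\gamma(\tau)=\gamma'(-1/(\tau+n))$, where $\gamma'$ has lower row
$(n\gamma_{21}-\gamma_{22},\gamma_{21})$. For $\tau\in\C_\gamma$ we have
$\tau+n\in\C'$ and $-1/(\tau+n)\in\C_{\gamma'}$. Since
$0\leq\gamma'_{21}<\gamma_{21}$, induction gives $(*)$. The case
$\gamma_{21}<0$ follows on replacing $x$ by $-x$, which replaces each $Q$ by
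$-Q$.

Let $\mathcal V_\xi$ be the span over $\mathcal M_\xi$ of the germs of the
entries of $\G$. By $(*)$ for $\gamma$ and $\gamma^{-1}$, its dimension is
constant on each orbit of $SL_2(\Z)$ in $\R$. Independent relations at $\xi$
give independent relations at nearby points, so the set where the dimension
is least is open. Every orbit is dense. Hence the dimension is a constant
$\rho$, and the relations at $\xi$ span the relations at all nearby points.

It follows that the set of $\xi$ at which a given list of entries is a basis
is open and closed. So is the set at which the germ of $f$ vanishes. We can
therefore choose $\J$ among the entries of $\G$, with $J_1=f$, so that it is
a basis at every $\xi$. Then $\G=R\J$ off a discrete set, for a unique matrix
$R$ meromorphic near $\R$. By uniqueness $R$ is periodic, so it is
meromorphic on a horizontal strip.

We claim that $R$ extends to $\C$. Let $\Delta$ be a disk centered at $0$.
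For large $n$ the map $\gamma(\tau)=-1/(\tau-n)$ takes the closure of
$\Delta$ into the strip. Applying $(*)$ to $\gamma^{-1}$ on $\gamma\Delta$
gives $\G(x)=Y(x)\J(\gamma x)$, with $Y$ meromorphic on $\Delta$. Let $Y_0$
consist of the rows of $Y$ that belong to $\J$. It is invertible, because
the $J_i$ are independent. So $R=YY_0^{-1}$ extends to $\Delta$, which proves
the claim.

Now $(*)$ and $\G=R\J$ give a meromorphic $W_\gamma$ on each relatively
compact $\Omega\subset\C_\gamma$. Exhaust $\C_\gamma$ by connected sets
$\Omega$ that meet $\R$. By independence the resulting matrices agree on the
real axis, so they patch together. They are invertible because
$\J\circ\gamma$ is also a basis. \qed

\begin{cor}
Let $f$ be the Witten--Reshetikhin--Turaev invariant of a framed link in a
closed oriented $3$-manifold, the Turaev--Viro invariant of a compact
$3$-manifold with boundary, or the Kashaev invariant of a link. Unless $f$
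vanishes off a discrete set, it is the first entry of a vector as in
Theorem \ref{main}.
\end{cor}

\proof Combine Lemma \ref{inH} and Theorem \ref{main}. \qed

\begin{cor}
For each such $f$ there are convergent power series $A_0,\dots,A_\rho$, not
all zero, such that for all large integers $r$
\[ \sum_{n=0}^{\rho}A_n\Big(\frac1r\Big)\,f\Big(\frac1{r+n}\Big)=0. \]
\end{cor}

\proof The germs at $0$ of the functions $f(x/(nx+1))$, $0\leq n\leq\rho$,
lie in the $\rho$-dimensional space $\mathcal V_0$. Take a linear relation,
clear denominators, and put $x=1/r$. \qed

The next lemma will let us dispense with the other entries of $\J$. It
expresses $f(-1/x)$ through translates of $f$ by maps that have no pole
at $0$.

\begin{lemma}\label{translate}
Let $f\in\HH$ and let $\mathcal I\subset\R$ be an open interval. There are
$\delta_1,\dots,\delta_s\in SL_2(\Z)$ with $\delta_i(0)\in\mathcal I$ such
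that the germs of the $f\circ\delta_i$ at $0$ are independent, and such that
at every small $\xi>0$ the germ of $f(-1/x)$ lies in their span over
$\mathcal M_\xi$.
\end{lemma}

\proof Let $\mathcal U_\xi\subset\mathcal V_\xi$ be the span of the germs of
the $f\circ\gamma$ with $\gamma\xi\in\mathcal I$. If $\delta\xi\neq\infty$,
composition with $\delta$ maps $\mathcal U_{\delta\xi}$ onto
$\mathcal U_\xi$. The germs have meromorphic coordinates in the basis $\J$,
so germs that are independent at $\xi$ remain independent nearby. The set
where $\dim\mathcal U_\xi$ is greatest is thus open and invariant, and so it
is all of $\R$. Hence translates that form a basis of $\mathcal U_\xi$ also
form a basis at nearby points.

The condition $f\in\mathcal U_\xi$ is now given locally by the identical
vanishing of meromorphic minors. So it holds on an open and closed set. It
holds on $\mathcal I$, and therefore everywhere. It follows that
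$f\circ\gamma\in\mathcal U_\xi$ whenever $\gamma\xi\neq\infty$. Take the
$f\circ\delta_i$ to be a basis of $\mathcal U_0$. \qed

\section{Hyperbolic Volume}

We now show that the coefficients in Proposition \ref{identity} can be
exponentially small. This forces the functions they multiply to be
exponentially large.

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin s|\,ds$. The {\em volume} of
a triple of nonnegative angles with sum $\pi$ is the sum of the values of
$\Lambda$ on them. It is the volume of an ideal tetrahedron, so it is
nonnegative. An {\em angle structure} on the state sum (\ref{state}) is a
pair $\vartheta,\eta\in\R^d$ with the following properties.
\begin{itemize}
\item[(a)] $E_\nu(-\vartheta)=0$ for all $\nu$, and
$\eta+\nabla P(-\vartheta)$ is a real linear combination of the
$\nabla E_\nu$.
\item[(b)] For $i\notin F$ we have $0\leq\vartheta_i<1$ and $\eta_i=0$.
\item[(c)] For $i\in F$ the three angles
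\[ \big(2\pi\vartheta_i,\ \ \tfrac\pi2-\pi\vartheta_i+2\pi\eta_i,\ \
\tfrac\pi2-\pi\vartheta_i-2\pi\eta_i\big) \]
are nonnegative.
\end{itemize}
Its volume is the sum of the volumes of the triples in (c).

\begin{lemma}\label{sine}
Suppose the real numbers $\vartheta,\eta$ give a triple as in {\rm(c)}, of
volume $V$. There is a constant $C$ such that
\[ \Big|S\Big(\frac{\vartheta+iy}{x}+\kappa\Big)\Big|\leq
C\exp\Big(-\frac{V}{2\pi x}-\frac{2\pi\eta y}{x}+C|y|\Big) \]
for $\tau=x\in(0,\frac13)$, $1\leq\kappa\leq2$ and $y\in\R$.
\end{lemma}

\proof Let $\mathsf L(w)=\int_0^w\log(2\sin\pi s)\,ds$ on the strip
$0\leq\re w\leq1$. In (\ref{integral}) we have
$|\re\sinh((1-2w)s)|\leq\sinh s$. So replacing $\sinh(xs)$ by $xs$ changes
the real part by at most $\int_0^\infty(1/s-1/\sinh s)\,ds/2s$, which is
finite. The new integral is $\mathsf L(w)/x$, since both have second
derivative $\pi\cot(\pi w)/x$ and both vanish at $0$ and $\frac12$. Also
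$\re\mathsf L'(w)\leq\log2+\pi|\operatorname{Im}w|$. Hence the logarithm of
the left side is at most $x^{-1}\re\mathsf L(\vartheta+iy)+C(1+|y|)$.

It remains to show that
$\re\mathsf L(\vartheta+iy)+2\pi\eta y\leq-V/2\pi$. By continuity we may
assume that the three angles are positive. The derivative of the left side
in $y$ is $2\pi\eta-\arctan(\cot\pi\vartheta\tanh\pi y)$. So the maximum is
attained where
\[ e^{2\pi y}=\frac{\sin(\frac\pi2-\pi\vartheta+2\pi\eta)}
{\sin(\frac\pi2-\pi\vartheta-2\pi\eta)}. \]
The derivative of the maximum with respect to $\eta$ is $2\pi y$, and this is
also the derivative of $-V/2\pi$. At $\eta=0$ both equal
$-\Lambda(\pi\vartheta)/\pi$, by the duplication formula for $\Lambda$. \qed

\begin{prop}\label{small}
Let $f$ be a linear combination, with coefficients $\chi c^s$, of state sums
that have angle structures of volume at least $V$. For every open interval
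$\mathcal I$ there are $\delta_1,\dots,\delta_s\in SL_2(\Z)$ with
$\delta_i(0)\in\mathcal I$, and a constant $C$, such that
\[ |f(-1/x)|\leq x^{-C}e^{-V/2\pi x}\max_i|f(\delta_ix)| \]
for every sufficiently small rational $x>0$.
\end{prop}

\proof We first pass to box sums. By (a) there are real numbers $l_\nu^*$
such that $P+\sum l_\nu E_\nu/m_0$ has gradient $(-\eta,0)$ at
$(-\vartheta,l^*)$. Use (\ref{delta}) with $l_0=\lceil l_\nu^*\rceil$, and
give the new variable the values $\vartheta=l_0-l_\nu^*$ and $\eta=0$. The
box sums of Lemma \ref{box} then have angle structures of the same volume.

Consider one of them, with $P=Q+\lambda\cdot k$. A constant term in $P$ only
contributes a factor of modulus one. Condition (a) says that
$\eta=B\vartheta-\lambda$. In the proof of Proposition \ref{identity} take
$o_i=\vartheta_i/x+1$, which satisfies $0<xo_i<1$ for small $x$. On all the
contours, and in the strips between them,
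$v_i=(\vartheta_i+iy_i)/x+\kappa_i$ with $0\leq\kappa_i\leq1$. Thus
\[ \big|e(-xQ(v)+\lambda\cdot v)\big|\leq
\exp\big(2\pi\,\eta\cdot y/x+C|y|\big). \]
Lemma \ref{sine} applies to each factor $S$, and the terms in $\eta$ cancel.
The denominators $1-\zeta e(-xv_i/m)$ are bounded below by a multiple of $x$.
So the integrand of (\ref{w}) is at most
\[ Cx^{-d}\exp\Big(-\frac{V}{2\pi x}
+\Big(C-\frac{2\pi N}m\Big)\sum_i|y_i|\Big), \]
with $C$ independent of $x$ and $N$. The other integrands used to prove
(\ref{bez}) decay at the same rate. Hence one value of $N$ serves for all
small $x$. The integrals (\ref{w}) are analytic in $x$: by (\ref{asym}) the
rates of decay along the rays $o_i\pm iy/\sqrt\tau$ vary continuously with
$\tau$, so convergence persists for $\tau$ near $x$.

We obtain $f(-1/x)=\sum w_n(x)g_n(x)$ for every small rational $x>0$, with
$g_n\in\HH$ and $|w_n|\leq x^{-C}e^{-V/2\pi x}$. By Theorem \ref{main} choose
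$\J$ so that $f$ and the $g_n$ are meromorphic combinations of its entries.
A discrete subset of $\R$ misses a punctured neighborhood of $0$. So, with
a new $C$,
\[ f(-1/x)=\mathbf w(x)\J(x),\qquad
\|\mathbf w(x)\|\leq x^{-C}e^{-V/2\pi x}, \]
for every small rational $x>0$, where the row vector $\mathbf w$ is analytic
on an interval $(0,\varepsilon)$.

Take the $\delta_i$ from Lemma \ref{translate}. Since
$\delta_i(0)\neq\infty$, the column vector with entries $f(\delta_ix)$ equals
$Y(x)\J(x)$ for every small rational $x\neq0$, where $Y$ is meromorphic at
$0$ and has independent rows. Let $Y'$ be a right inverse of $Y$ that is
meromorphic at $0$. By Lemma \ref{translate} and the independence of the
$J_i$, the vector $\mathbf w$ lies in the row space of $Y$ for small $x>0$.
So $\mathbf w=\mathbf wY'Y$, and
\[ f(-1/x)=\sum_i\big(\mathbf w(x)Y'(x)\big)_i\,f(\delta_ix). \]
The entries of $Y'$ are bounded by a power of $1/x$. \qed

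To apply this to (\ref{tv}) we need a fact about tetrahedra whose vertices
are ideal or hyperideal. Hyperideal vertices are truncated along their polar
planes. We also allow flat tetrahedra, which have volume zero, angle $\pi$ on
two opposite edges, and angle $0$ on the others.

Given real numbers $\theta_e$ on the six edges, let $\sigma_i$ be half their
sum at the vertex opposite the $i$th face. For $j\leq3$ let $\kappa_j$ be
half their sum outside the $j$th pair of opposite edges, and let
$\kappa_4=0$. Note that $\sum\sigma_i=\sum\kappa_j$.

\begin{lemma}\label{tet}
Suppose the $|\theta_e|$ are the dihedral angles of such a tetrahedron
$\Delta$. There are real numbers $s_1,s_2$ for which the eight triples
\begin{equation}\label{triples}
\begin{gathered}
\big(s_1-s_2,\ \ \tfrac\pi2+\sigma_i-s_1,\ \ \tfrac\pi2-\sigma_i+s_2\big),
\qquad 1\leq i\leq4,\\
\big(\pi-s_1+s_2,\ \ \kappa_j-s_2,\ \ s_1-\kappa_j\big),\qquad 1\leq j\leq4,
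\end{gathered}
\end{equation}
are nonnegative and have total volume at least $2\vol(\Delta)$.
\end{lemma}

\proof Let $\mathcal D\subset\R^6$ be the convex open set on which the sum of
the $|\theta_e|$ at each vertex is less than $\pi$, and suppose first that
$\theta\in\mathcal D$. Each $2(\kappa_j-\sigma_i)$ is a signed sum of the
three numbers at some vertex, so $|\kappa_j-\sigma_i|<\pi/2$. Put
\[ U(s)=\sum_j\Lambda(s-\kappa_j)+\sum_i\Lambda(\tfrac\pi2+\sigma_i-s). \]
On each of the intervals
\[ \big(\max\kappa_j,\ \tfrac\pi2+\min\sigma_i\big),\qquad
\big(\max\sigma_i-\tfrac\pi2,\ \min\kappa_j\big) \]
the function $U$ is analytic, and $U'$ tends to infinity with opposite signs
at the two ends. Let $s_1$ and $s_2$ be critical points in the first and the
second. The triples (\ref{triples}) are then positive, and their total
volume is $U(s_1)-U(s_2)$.

With $\zeta=e^{-2is}$, both critical points satisfy
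\[ \prod_j\big(1-\zeta e^{2i\kappa_j}\big)
=\prod_j\big(1+\zeta e^{2i\sigma_j}\big). \]
After division by $\zeta$ this is a quadratic equation. Since
$0<s_1-s_2<\pi$, we have found its two roots, and they are distinct. Thus
$U(s_1)-U(s_2)$ is an analytic function on $\mathcal D$.

The points of $\mathcal D$ with positive coordinates are the dihedral angles
of the strictly hyperideal tetrahedra \cite{BB}. For these, the formula of
Murakami--Yano and Ushijima \cite{MY}, \cite[Theorem 1.1]{U} states that the
volume is half the difference of the values of $U$ at the two roots. So
$U(s_1)-U(s_2)=2\vol(\Delta)$ there.

We show that this function is even in each $\theta_e$. By Schl\"afli's
formula its differential at positive angles is $-\sum\ell_e\,d\theta_e$. The
edge lengths are given by
\[ \sinh\ell_e=\sin\theta_e\,\sqrt{-\det\Gamma/(\Gamma'\Gamma'')}. \]
Here $\Gamma$ is the Gram matrix, with entries $1$ and $-\cos\theta$, and
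$\Gamma',\Gamma''$ are its principal minors belonging to the two ends of $e$.
At $\theta=0$ we have $\det\Gamma=-16$ and $\Gamma'=\Gamma''=-4$. So the form
$\sum\ell_e\,d\theta_e$ extends analytically near $0$, and is unchanged when
any $\theta_e$ changes sign. Hence $U(s_1)-U(s_2)$ is even near $0$, and
therefore on all of $\mathcal D$.

If $\Delta$ has ideal vertices or is flat, apply this to
$(1-\varepsilon)\theta$ and take a limit point of $(s_1,s_2)$ as
$\varepsilon\to0$. In the first case volume is continuous in the angles
\cite{Ri}. In the second we only need the total volume to be nonnegative.
\qed

\begin{theorem}\label{volume}
Let $M$ be a compact $3$-manifold with nonempty boundary that is hyperbolic,
either of finite volume with cusps or with totally geodesic boundary. For
every open interval $\mathcal I\subset\R$ there are
$\gamma_1,\dots,\gamma_s\in SL_2(\Z)$ with $\gamma_i(\infty)\in\mathcal I$,
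and a constant $C$, such that
\[ \max_i|TV_M(\gamma_iX)|\ \geq\ X^{-C}e^{\vol(M)X/\pi}\,|TV_M(X)| \]
for every rational $X\geq C$.
\end{theorem}

\proof By Epstein and Penner \cite{EP} and Kojima \cite{Ko}, $M$ decomposes
into convex polyhedra with ideal or truncated hyperideal vertices. Cone each
polyhedron from a vertex, and insert flat tetrahedra where the two
subdivisions of a face disagree \cite{PW,FP}. This gives an ideal
triangulation by tetrahedra of the kind in Lemma \ref{tet}. Their volumes add
up to $\vol(M)$, and the angles around each edge add up to $2\pi$.

Write $f_M$ as a combination of state sums as in Lemma \ref{inH}. Each of them
has $P=\frac12\sum_e\epsilon_e(n_e+1)$ for some signs $\epsilon_e$. The
variables outside $F$ are the $n_e+1$. Each face contributes to $F$ the
variables $\alpha+1$ and $c-1-(\alpha-n)$, one of the latter for each of its
colors $n$. Each tetrahedron contributes $z-\alpha_i$ and $\beta_j-z$ for
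$1\leq i,j\leq4$, where $\beta_4=c-2$. Condition (a) asks for two things.
With $c$ replaced by $0$, the variables must take the values $-\vartheta$ at
some real choice of the $n_e$ and $z$. Also $\eta\cdot k+P$ must be
independent of the $n_e$ and $z$.

In each tetrahedron let $\theta_e$ be $-\epsilon_e$ times the dihedral angle,
and apply Lemma \ref{tet}. Assign the first four triples of (\ref{triples})
to the $z-\alpha_i$ and the last four to the $\beta_j-z$. Assign $(\pi,0,0)$
to the variables of the faces, and $\vartheta=\eta=0$ to the $n_e+1$.

For the first requirement take every $n_e=-1$, and
$z=-\frac32-(s_1-s_2)/2\pi$. Then $\alpha=-\frac32$ and $\beta_j=-2$. The
variables of the faces equal $-\frac12$, and
\[ z-\alpha_i=-\frac{s_1-s_2}{2\pi},\qquad
\beta_j-z=-\frac{\pi-s_1+s_2}{2\pi}, \]
as required.

For the second, a tetrahedron contributes to $\eta\cdot k$ the expression
\[ \frac1{4\pi}\sum_i(2\sigma_i-s_1-s_2)(z-\alpha_i)
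+\frac1{4\pi}\sum_j(2\kappa_j-s_1-s_2)(\beta_j-z). \]
The coefficient of $z$ vanishes because $\sum\sigma_i=\sum\kappa_j$. An edge
$e$ of the tetrahedron occurs in two sums $\alpha_i,\alpha_{i'}$ and two sums
$\beta_j,\beta_{j'}$. The coefficient of its color is
\[ \frac{\kappa_j+\kappa_{j'}-\sigma_i-\sigma_{i'}}{4\pi}
=\frac{\theta_e}{4\pi}. \]
Around an edge of the triangulation these add up to $-\epsilon_e/2$, which
cancels the coefficient of $n_e$ in $P$.

So each state sum has an angle structure of volume at least $2\vol(M)$. Apply
Proposition \ref{small} with the interval $-\mathcal I$ and $x=1/X$, and put
$\gamma_i(X)=-\delta_i(1/X)$. This gives
\[ |f_M(-X)|\leq X^Ce^{-\vol(M)X/\pi}\max_i|f_M(-\gamma_iX)|. \]
Finally $TV_M=\{1\}^gf_M$ is an even function and $g\geq0$. The factor
$|\{1\}|$ is at most $2$ at $X$, and at least a constant times $1/X$ at
$\gamma_iX$. \qed

\begin{cor}
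For $M$ as in Theorem \ref{volume}, the points $\gamma(\infty)$, with
$\gamma\in SL_2(\Z)$ such that
\[ \limsup_{r\to\infty,\ r\ \mathrm{odd}}\ \frac{2\pi}{r}
\log\big|TV_M\big(\gamma(r/2)\big)\big|\ \geq\ \vol(M), \]
are dense in $\R$.
\end{cor}

\proof Take $X=r/2$, where $TV_M(X)=1$. One of the $\gamma_i$ attains the
maximum for infinitely many $r$. \qed

\end{document}
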